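\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{col}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[2]{\langle #1\rangle_{#2}}

\title{Network stability under fair bandwidth sharing\\ with only first moments}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A long-standing question about the bandwidth sharing model of Massouli\'e and Roberts is whether fair policies stabilize every subcritical network when interarrival and service times have general distributions. Bramson proved this for weighted max--min fair policies and service times with $2+\delta$ moments. For weighted $\alpha$-fair policies, it is known under a light-tail restriction. We show that finite means suffice in both cases. The same holds for every policy that maximizes a sum of increasing concave utilities with infinite slope at zero, over any convex capacity region. For stationary ergodic input, the occupation measures of the network put arbitrarily little mass outside bounded sets. For renewal input, a stationary distribution always exists, and under the usual conditions on the interarrival times the network is positive Harris recurrent if and only if it is subcritical. The proof is pathwise, and proceeds by induction on the routes.
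\end{abstract}

\section{Introduction}\label{s1}

In the model of Internet congestion control due to Massouli\'e and Roberts \cite{MR}, documents arrive at random on the routes of a network and compete for its bandwidth until they have been transferred. The bandwidth is usually divided by a weighted $\alpha$-fair policy \cite{MW}, $\alpha\in(0,\infty)$, or by a weighted max--min fair policy. One expects the network to be stable whenever the load on each link is below its capacity. For Poisson arrivals and exponential service times, this was proved by de Veciana, Lee and Konstantopoulos \cite{DLK} and by Bonald and Massouli\'e \cite{BM}. The corresponding question for renewal arrivals and arbitrary service times, under weighted $\alpha$-fair or more general policies, is stated as an open problem by Gromoll and Williams \cite{GW}.

There are several partial answers. Massouli\'e \cite{Mas} treated proportional fairness with phase-type service times. Bramson \cite{Br} proved positive Harris recurrence for weighted max--min fair policies when the service times have $2+\delta$ moments, and left the case of fewer moments undecided. For weighted $\alpha$-fair policies, Paganini, Tang, Ferragut and Andrew \cite{PTFA} found a Lyapunov function for the fluid model of \cite{GW}, and Fu and Williams \cite{FW} removed the smoothness assumptions from their argument. These papers show that fluid solutions tend to zero when the service times have finite means, and reach zero in finite time when they have a moment of order greater than one. To pass from the fluid model to the stochastic network, \cite{PTFA} relies on a theorem of Lee \cite{Lee}. This imposes a light-tail restriction, which phase-type distributions satisfy. More general utilities were studied by Ye, Ou and Yuan \cite{YOY}, who also consider bursty arrivals, and, in a large capacity regime, by Chiang, Shah and Tang \cite{CST}. Their assumptions on the service times are discussed in \cite{GW}.

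In this paper, we answer the question affirmatively, assuming only that the means are finite. One argument covers max--min fair policies, $\alpha$-fair policies, and policies given by general concave utilities, which need not be homogeneous and may differ from route to route. The main estimate uses no independence.

\subsection*{Description of the model}

There is a finite set $\cR$ of routes, with $R=|\cR|$. The $k$th document on route $r$ arrives at time $T_r(k)=\xi_r(1)+\cdots+\xi_r(k)$ and has service time $S_r(k)$. The first arrival time $\xi_r(1)$ belongs to the initial state. We call the input \emph{ergodic} if, for each $r$,
\[
\bigl(\xi_r(k+1),S_r(k)\bigr),\qquad k=1,2,\ldots,
\]
is a stationary ergodic sequence of pairs of positive random variables with finite means $1/\nu_r$ and $m_r$. Different routes may depend on each other arbitrarily. If, in addition, all of these variables are independent, we speak of \emph{renewal} input. The load on route $r$ is $\rho_r=\nu_rm_r$.

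The \emph{capacity region} $\cC\subset[0,\infty)^{\cR}$ is compact and convex, contains a strictly positive vector, and contains $\Lambda'$ whenever $0\le\Lambda'\le\Lambda\in\cC$. The standard example is $\cC=\{\Lambda\ge0:A\Lambda\le c\}$, where $c>0$ lists the link capacities and $A\ge0$ has no zero column. The network is \emph{subcritical} if
\begin{equation}\label{sub}
(1+\eps_0)\rho\in\cC\qquad\text{for some }\eps_0>0.
\end{equation}
In the example, this says that $A\rho<c$.

Let $z_r$ be the number of documents on route $r$, and let $\cR'=\{r:z_r>0\}$. A \emph{policy} assigns to each $z=(z_r)$ a vector $\Lambda=\Lambda(z)\in\cC$ that vanishes off $\cR'$. Each document on $r\in\cR'$ is served at rate $\lambda_r=\Lambda_r/z_r$, and leaves when its service is complete. We call a policy \emph{fair} if it is of one of the following two types.
\begin{itemize}
\item \emph{Weighted max--min fair.} For given weights $w_r>0$, the vector $\Lambda(z)$ maximizes $\min_{r\in\cR'}\lambda_r/w_r$.
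\item \emph{Utility maximizing.} The vector $\Lambda(z)$ maximizes $\sum_{r\in\cR'}z_rg_r(\lambda_r)$. Here $g_r:(0,\infty)\to\mathbb R$ is concave and nondecreasing, $g_r(0)=g_r(0+)\ge-\infty$, and the right derivative satisfies
\begin{equation}\label{slope}
g_r'(y+)\to\infty\qquad\text{as }y\downarrow0.
\end{equation}
\end{itemize}
When there are several maximizers, any of them may be chosen. The weighted $\alpha$-fair policies correspond to $g_r(y)=w_ry^{1-\alpha}/(1-\alpha)$, or to $w_r\log y$ if $\alpha=1$. Under a fair policy, $\lambda_r>0$ for all $r\in\cR'$, since otherwise a small move toward a vector that is positive on $\cR'$ would increase the objective.

The state $x$ of the network consists of the residual service times of the documents on each route, together with the residual interarrival times $u_r$. We write $X(t)$, $Z(t)$ and $U(t)$ for the values of $x$, $z$ and $u$ at time $t$. The size of a state is measured by
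\begin{equation}\label{norm}
\|x\|=\sum_rz_r+(\text{largest residual service time})+\max_ru_r,
\end{equation}
where the middle term is $0$ for an empty network. We set $A_L=\{x:\|x\|\le L\}$.

\subsection*{Main results}

\begin{theorem}\label{t1}
Consider a subcritical network with a fair policy and ergodic input. For each $\eta>0$, there is a constant $L$ such that, for every initial state,
\begin{equation}\label{tight}
\limsup_{T\to\infty}\frac1T\int_0^T1\{\|X(t)\|>L\}\,dt\le\eta\qquad\text{almost surely}.
\end{equation}
\end{theorem}

For renewal input, $X(\cdot)$ is a Markov process, and Theorem \ref{t1} has the following consequence. The terminology is reviewed in Section \ref{s2}.

\begin{theorem}\label{t2}
Consider a subcritical network with a fair policy and renewal input.

\textup{(a)} The process $X(\cdot)$ has a stationary probability distribution.

\textup{(b)} If each set $A_L$ is petite, then $X(\cdot)$ is positive Harris recurrent.
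\end{theorem}

The norm used in \cite{Br} is bounded on each $A_L$, so the petiteness hypothesis there implies ours. Part (b) thus extends Theorem 1.2 of \cite{Br} from $2+\delta$ moments to first moments, and from max--min fair policies to all fair policies. The hypothesis in (b) holds under two familiar conditions on each route:
\begin{gather}
\mathbb P(\xi_r(2)>s)>0\quad\text{for all }s,\label{unb}\\
\text{for some $j$, the law of $\xi_r(2)+\cdots+\xi_r(j)$ has a nonzero absolutely continuous part.}\label{spr}
\end{gather}

\begin{col}\label{c1}
Consider a network with a fair policy and renewal input satisfying \eqref{unb} and \eqref{spr}. Then $X(\cdot)$ is positive Harris recurrent if and only if the network is subcritical.
\end{col}

The remaining assumptions cannot simply be dropped. Finite means are needed to define the loads. Some condition such as petiteness is needed in Theorem \ref{t2}(b), because two routes whose interarrival times all equal $1$ keep their phase difference forever. The role of \eqref{slope} is shown by an example from \cite{BM}. Take two links of capacity $1$, with route $0$ using both and routes $1$ and $2$ using one each. Linear utilities with $g_0'<g_1'=g_2'$ serve route $0$ only when the other two routes are empty. With Poisson arrivals, route $0$ is then overloaded if $\rho_0>(1-\rho_1)(1-\rho_2)$, and this is compatible with \eqref{sub}.

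Unlike Theorem 1.1 of \cite{Br}, Theorem \ref{t1} is not a drift inequality. We obtain no rates of convergence and no moment bounds.

\subsection*{Outline of the paper and main ideas}

Section \ref{s2} derives Theorem \ref{t2} and Corollary \ref{c1} from Theorem \ref{t1}. Section \ref{s3} reduces Theorem \ref{t1} to three propositions, which are proved in the rest of the paper.

The first proposition, proved in Section \ref{s4}, attaches a \emph{price} to each route. For a utility maximizing policy, this is the marginal utility $g_r'(\lambda_r)$. High prices mean slow service, and we must show that they are rare. The second proposition, proved in Section \ref{s5}, bounds $Z_r(t)$ by the contents of a fluid queue, except on a set of times of arbitrarily small density. It is the only probabilistic step in the proof of Theorem \ref{t1}.

The third proposition is deterministic. It says that if these exceptional times are sparse in an interval, then high prices are rare in it. Its starting point, in Section \ref{s6}, is an inequality that balances the work arriving and the work served while the price of a route exceeds a given level. We owe to \cite{PTFA} the idea of combining such a balance with the first-order optimality condition at the actual allocation. The comparison of a route with an equilibrium population, which we also use, underlies the norm $|\cdot|_L$ of \cite{Br}.

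Prices are uncontrolled at the exceptional times, so they have to be truncated. The inequality is then useful only if some bound on the prices is already known. We supply this bound by induction on the set of routes whose populations are not assumed to be under control. On a short interval, the population of some route cannot grow much, and that route can be removed from the set. This is done in Section \ref{s7}. In Section \ref{s8}, we treat a long interval by approaching a typical time through a geometrically shrinking sequence of short intervals, with the prices falling at each stage. The constants are ordered so that the tails of the service times need only tend to zero in mean, at no particular rate.

\subsection*{Notation}

Intervals are compact and have positive length, and $|B|$ is the Lebesgue measure of a set $B$ of times. We write $\av{f}{I}=|I|^{-1}\int_If(t)\,dt$. The symbols $\vee$ and $\wedge$ denote maximum and minimum, $y^+=y\vee0$, and $\mathbf 1=(1,\ldots,1)$.

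\section{Markov process background}\label{s2}

Throughout this section, the input is renewal and the policy is fair.

\subsection*{The process and its recurrence}

We list the residual service times on each route in increasing order. The states with a given $z$ then form a subset of a Euclidean space, and the state space $\cX$ is the disjoint union of these sets. It is locally compact, separable and metrizable, and the sets $A_L$ are closed. The right continuous process $X(\cdot)$ is piecewise deterministic and strong Markov; see \cite{Da} and Section 2 of \cite{Br}. Its semigroup is denoted by $P^t$.

A nonempty Borel set $A$ is \emph{petite} if there are a probability measure $q$ on $(0,\infty)$ and a nonzero measure $\varphi$ on $\cX$ with
\begin{equation}\label{pet}
\int_0^\infty P^t(x,\cdot)\,q(dt)\ge\varphi(\cdot)\qquad\text{for all }x\in A.
\end{equation}
The process is \emph{Harris recurrent} if, for some nonzero $\sigma$-finite measure, it almost surely spends infinite time in each set of positive measure, from every initial state. It then has a $\sigma$-finite stationary measure, unique up to a constant factor. It is \emph{positive Harris recurrent} if this measure is finite. We use the following criterion of Meyn and Tweedie \cite{MT}, quoted as Theorem 2.1(a) in \cite{Br}: if a closed petite set is reached almost surely from every state, then the process is Harris recurrent.

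\subsection*{Theorem \ref{t2} and its corollary}

\begin{proof}[Proof of Theorem \ref{t2}]
(a) We use the Krylov--Bogoliubov argument. Fix $x$ and set $\pi_T=T^{-1}\int_0^TP^t(x,\cdot)\,dt$. On $A_L$, only finitely many values of $z$ occur, so all documents are served at a rate of at least some $\lambda_0>0$. While $X(t)\in A_L$, a given document therefore spends at most $h/\lambda_0$ units of time with residual service time below $h$. Also, $U_r(t)<h$ for at most $h$ units of time per arrival. The set of states in $A_L$ whose residual times are all at least $h$ is compact. The number of arrivals grows linearly, so by \eqref{tight}, taking $L$ large and then $h$ small, the measures $\pi_T$ are tight as $T\to\infty$. Let $\pi$ be a limit point.

We next check continuity in the initial state. Let $x_n\to x'$, and run the corresponding processes $X^n$ and $X'$ with the same input. For large $n$, they have the same documents. The arrival time of document $i$ (taken to be $0$ for an initial document) and its service time converge to their values $T_i$ and $S_i$ under $X'$. Any subsequence has a further subsequence along which each departure time converges to some $D_i\in[T_i,\infty]$. Define $Z^\infty$ by counting document $i$ on $[T_i,D_i)$. Then $Z^n(t)\to Z^\infty(t)$ for all $t$ other than the $T_i$ and $D_i$. The service rates are bounded and positive, so bounded convergence shows that $D_i$ is the time at which $\int_{T_i}^t\lambda_r(Z^\infty(s))\,ds$ reaches $S_i$, where $r$ is the route of $i$. These relations determine the evolution event by event, so the $D_i$ are the departure times under $X'$. Hence $X^n(t)\to X'(t)$ for all but countably many $t$.

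Consequently, if $f$ is bounded and continuous, so is $f_{s,h}=h^{-1}\int_s^{s+h}P^tf\,dt$. Since $|\pi_T(f_{s,h})-\pi_T(f)|\le2(s+h)\sup|f|/T$, we get $\pi(f_{s,h})=\pi(f)$. Letting $h\downarrow0$ and using right continuity gives $\pi(P^sf)=\pi(f)$.

(b) Take $L$ as in Theorem \ref{t1}, with $\eta=1/2$. The closed petite set $A_L$ is reached almost surely from every state, so $X(\cdot)$ is Harris recurrent. Its stationary measure is unique up to a constant factor, and so is finite by (a).
\end{proof}

\begin{proof}[Proof of Corollary \ref{c1}]
We first show that $A_L$ is petite, by the standard argument sketched in \cite{Br}. The convolution of a nonzero bounded subprobability density with itself is continuous, and hence bounded below on an interval. Taking further convolutions in \eqref{spr}, we find $j_r$, $b_r$ and $c>0$ such that the law of $\xi_r(2)+\cdots+\xi_r(j_r)$ dominates $c$ times Lebesgue measure on $[b_r,b_r+L+1]$. For $x\in A_L$, the law of $T_r(j_r)$ then dominates $c$ times Lebesgue measure on $B_r=[b_r+L,b_r+L+1]$.

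Consider the event that, for all $r$,
\[
T_r(j_r)\in B_r,\qquad S_r(k)\le2m_r\ \text{ for }k\le j_r,\qquad\xi_r(j_r+1)>t_*.
\]
On this event, the number of documents seen by time $t_*$, their service times and their arrival times are bounded by constants that depend on neither $x$ nor $t_*$. So, for a large fixed $t_*$, the network is empty at time $t_*$, and $U_r(t_*)=T_r(j_r)+\xi_r(j_r+1)-t_*$. By independence and \eqref{unb}, \eqref{pet} holds for $A_L$, with $q$ the point mass at $t_*$ and $\varphi$ a nonzero measure on the set $\cX_0$ of empty states. Subcriticality was not used here.

Sufficiency now follows from Theorem \ref{t2}(b). Conversely, suppose that $\pi$ is a stationary probability distribution. For large $L$, \eqref{pet} gives $\pi_0:=\pi(\cX_0)\ge\pi(A_L)\varphi(\cX_0)>0$. Start the process from $\pi$. By the ergodic theorem, with positive probability the network is empty for a limiting fraction of time that is at least $\pi_0$. On this event, let $T\to\infty$ through times at which it is empty. All work that has arrived by such a time has been served, so $\av{\Lambda}{[0,T]}\to\rho$. Since $\cC$ is closed and convex and contains $0$, this gives $\rho\in(1-\pi_0)\cC$, which implies \eqref{sub}.
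\end{proof}

\section{Summary of the proof of Theorem \ref{t1}}\label{s3}

From now on, the assumptions of Theorem \ref{t1} are in force. We measure work on route $r$ in units of $(1+\eps_0)\rho_r$. This preserves both types of fair policy, and gives $\mathbf 1\in\cC$ and $\rho_r<1$. Fix $\eps\in(0,1/6)$ with
\[
\rho_r<\hat\rho:=1-6\eps\qquad\text{for all }r,
\]
and set $\sigma=1-3\eps$ and $\beta=(1-4\eps)/\sigma$. Then
\begin{equation}\label{const}
\hat\rho+2\eps=\beta\sigma,\qquad\tfrac12<\beta<1,\qquad(1+\eps)\sigma\le1-2\eps.
\end{equation}
Let $\bar\Lambda\ge1$ be the largest coordinate of any vector in $\cC$, and set
\[
C_1=1+R\bar\Lambda/\eps,\qquad C_0=3C_1.
\]
For an empty route, we put $\lambda_r=1$; the identity $\Lambda_r=\lambda_rz_r$ still holds. We write $a_r=1/\lambda_r$, which is the time needed per unit of service.

\subsection*{Prices}

The next proposition contains everything that we use about the policy.

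\begin{prop}\label{price}
There are a constant $\theta_*>0$, nondecreasing unbounded functions $\ell_r:[\theta_*,\infty)\to[1,\infty)$, and prices $p_r=p_r(z)\ge0$, such that for all $z$, $r$ and $\theta\ge\theta_*$,
\begin{align}
p_r\le\theta\quad&\text{implies}\quad\lambda_r\ell_r(\theta)\ge1,\label{P1}\\
p_r>\theta\quad&\text{implies}\quad\lambda_r\ell_r(\theta)\le1+\eps,\label{P2}
\end{align}
and, with $\bar p=\max_rp_r$,
\begin{equation}\label{P3}
\sum_rp_r(\Lambda_r-1+2\eps)\ge\eps\bar p.
\end{equation}
\end{prop}

We refer to numbers $\theta\ge\theta_*$ as \emph{levels}. Roughly, $\ell_r(\theta)$ is the value of $a_r$ at which the price of route $r$ is $\theta$. We abbreviate $\lambda_r(Z(t))$ to $\lambda_r(t)$, and similarly for $\Lambda_r$, $a_r$, $p_r$ and $\bar p$. A document that stays on route $r$ throughout $[s,t]$ receives service
\[
\Delta_r(s,t)=\int_s^t\lambda_r(v)\,dv.
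\]

\subsection*{Comparison with a fluid queue}

The next proposition contains what we need about the input.

\begin{prop}\label{input}
There are bounded nonincreasing functions $K_r:[0,\infty)\to[0,\infty)$, with $\int_0^\infty K_r(y)\,dy\le\hat\rho$, that have the following property. For each $\delta>0$, there is a constant $B$ such that, for every initial state, almost surely the inequalities
\begin{equation}\label{fluid}
Z_r(t)\le\int_0^tK_r(\Delta_r(s,t))\,ds+B+\frac\eps4a_r(t),\qquad r\in\cR,
\end{equation}
hold outside a set of times $t$ of upper density at most $\delta$.
\end{prop}

The integral in \eqref{fluid} has the form of the usual expression for the contents of a fluid processor sharing queue. We fix the functions $K_r$ from now on.

\subsection*{Exceptional sets and tame intervals}

The following definitions apply to any \emph{path}, by which we mean a function $Z:[0,\infty)\to\{0,1,\ldots\}^{\cR}$ with finitely many jumps in bounded intervals. For $I=[t_0,t_1]$, $t\in I$ and $\ell\ge0$, set
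\[
Y_r^I(t,\ell)=\int_{t_0}^tK_r(\Delta_r(s,t))\bigl(1-\ell\lambda_r(s)\bigr)^+ds.
\]
If $a_r$ were always equal to $\ell$, the fluid queue would hold at most $\hat\rho\ell$. The quantity $Y_r^I$ is the excess due to slower service during $I$.

The substitution $y=\Delta_r(s,t)$ gives $\int_{t_0}^tK_r(\Delta_r(s,t))\lambda_r(s)\,ds\le\hat\rho$. Since $(1-\ell\lambda)^+\le(1-\ell'\lambda)^++(\ell'-\ell)\lambda$ for $\ell\le\ell'$, it follows that
\begin{equation}\label{Ymon}
\hat\rho\ell+Y_r^I(t,\ell)\quad\text{is nondecreasing in }\ell.
\end{equation}

For $\cS\subseteq\cR$, $\gamma\in(0,\eps)$ and a level $\theta$, consider the inequalities
\begin{align}
Z_r(t)&\le\sigma\bigl(\ell_r(\theta)\vee a_r(t)\bigr),&&r\notin\cS,\label{E1}\\
Z_r(t)&\le\hat\rho\ell_r(\theta)+Y_r^I(t,\ell_r(\theta))+\gamma\bigl(\ell_r(\theta)\vee a_r(t)\bigr),&&r\in\cS.\label{E2}
\end{align}
Routes outside $\cS$ are bounded directly, whereas routes in $\cS$ are only compared with their own past. Let $\cE(I,\theta;\cS,\gamma)$ be the set of $t\in I$ at which at least one of these inequalities fails, and let
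\[
d(I,\theta;\cS,\gamma)=|\cE(I,\theta;\cS,\gamma)|/|I|.
\]
By \eqref{Ymon}, each inequality persists when $\theta$ is increased. So $\cE$ and $d$ are nonincreasing in $\theta$. We use this repeatedly without comment.

For $N\ge1$, we call $I$ \emph{$(\theta,N)$-tame} if
\[
\av{\bar p\wedge N\theta}{I}\le C_0\theta.
\]
Such an interval is also $(\theta,N')$-tame for $1\le N'\le N$. Set $\mu_I(u)=|\{t\in I:\bar p(t)>u\}|/|I|$. By Markov's inequality,
\begin{equation}\label{markov}
\mu_I(N\theta)\le C_0/N\qquad\text{if $I$ is $(\theta,N)$-tame}.
\end{equation}

\begin{prop}\label{main}
For each $\cS\subseteq\cR$, $\gamma\in(0,\eps)$ and $N\ge1$, there is a $\delta>0$ such that, for every path, interval $I$ and level $\theta$,
\[
d(I,\theta;\cS,\gamma)\le\delta\quad\text{implies that $I$ is $(\theta,N)$-tame}.
\]
\end{prop}

Only $\cS=\cR$ is needed for Theorem \ref{t1}; the other sets enter through the induction. It is essential that $\delta$ does not depend on $\theta$.

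\subsection*{Derivation of Theorem \ref{t1} from Propositions \ref{price}--\ref{main}}

Choose $N\ge1$ with $C_0/N\le\eta/2$. Take $\delta$ from Proposition \ref{main}, for $\cS=\cR$, $\gamma=\eps/2$ and this $N$. Take $B$ from Proposition \ref{input}, for $\delta/2$. Finally, choose a level $\theta$ with $\eps\ell_r(\theta)/4\ge B$ for all $r$.

Let $I=[0,T]$. The integral in \eqref{fluid} equals $Y_r^I(t,0)$, so by \eqref{Ymon}, \eqref{fluid} implies \eqref{E2}. Hence, almost surely, $d(I,\theta;\cR,\eps/2)\le\delta$ for all large $T$. By Proposition \ref{main} and \eqref{markov}, $\mu_I(N\theta)\le\eta/2$ for such $T$.

Let $\ell=\max_r\ell_r(N\theta)$. At times when $\bar p\le N\theta$, \eqref{P1} gives $\lambda_r\ge1/\ell$, and so $Z_r\le\bar\Lambda\ell$. Among such times, a document with service time $S$ spends at most $\ell(S-M)^+$ with residual service time above $M$. Likewise, an interarrival interval of length $\xi$ contains $(\xi-M)^+$ units of time at which $U_r>M$. The initial state contributes a finite amount of time of either kind. By the ergodic theorem, the upper density of the times at which $\|X(t)\|>R\bar\Lambda\ell+2M$ is therefore at most
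\[
\frac\eta2+\sum_r\nu_r\Bigl(\ell\,\mathbb E[(S_r(1)-M)^+]+\mathbb E[(\xi_r(2)-M)^+]\Bigr).
\]
This is at most $\eta$ for large $M$, which proves \eqref{tight}.\qed

\section{Construction of the prices}\label{s4}

In this section, we prove Proposition \ref{price}. Empty routes receive price $0$. They satisfy \eqref{P1} and \eqref{P2} because $\lambda_r=1\le\ell_r(\theta)$. If all routes are empty, \eqref{P3} is trivial, so assume that $\cR'\ne\varnothing$. For both types of policy, we compare $\Lambda$ with the feasible allocations
\[
\Lambda_r^h=(1-h)\Lambda_r+h,\qquad r\in\cR',\ h\in[0,1].
\]

\subsection*{Utility maximizing policies}

For $r\in\cR'$, let $p_r$ be the right derivative of $g_r$ at $\lambda_r$ if $\Lambda_r\le1$, and the left derivative otherwise. The right derivative at $h=0$ of $\sum_{r\in\cR'}z_rg_r(\Lambda_r^h/z_r)$ is $\sum_rp_r(1-\Lambda_r)$. By optimality, this is at most $0$, which implies \eqref{P3}.

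Set $\theta_*=1\vee\max_rg_r'(1+)$, and define $\ell_r$ by
\[
1/\ell_r(\theta)=\inf\{y>0:g_r'(y+)\le\theta\}.
\]
For $\theta\ge\theta_*$, the infimum is at most $1$, and it is positive by \eqref{slope}. It decreases to $0$ as $\theta\to\infty$. If $p_r\le\theta$, then $g_r'(\lambda_r+)\le\theta$, which gives \eqref{P1}. If $\lambda_r>1/\ell_r(\theta)$, then $g_r'(y+)\le\theta$ for some $y<\lambda_r$, and so $p_r\le\theta$ by concavity. This gives \eqref{P2}.

\subsection*{Weighted max--min fair policies}

Among the routes in $\cR'$ that minimize $\lambda_r/w_r$, there is one, say $r^*$, with $\Lambda_{r^*}\ge1$. Otherwise, $\Lambda^h$ would have a larger minimum for small $h>0$. Choose $q\ge1$ with $R(1+\eps)^{-q}\le\eps$, and set
\[
p_{r^*}=\bigl((1+\eps)w_{r^*}a_{r^*}\bigr)^q,\qquad p_r=(w_ra_r)^q\quad\text{for }r\in\cR'\setminus\{r^*\}.
\]
With $\theta_*=\max_rw_r^q$ and $\ell_r(\theta)=\theta^{1/q}/w_r$, properties \eqref{P1} and \eqref{P2} are immediate. Moreover, $p_{r^*}=\bar p$, and every other price is at most $(1+\eps)^{-q}\bar p$. The sum in \eqref{P3} is therefore at least $2\eps\bar p-R(1+\eps)^{-q}\bar p\ge\eps\bar p$.\qed

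\section{Upper bounds on $Z_r(t)$}\label{s5}

In this section, we prove Proposition \ref{input}. We separate the documents into those that obey a leaky bucket constraint and a remainder that carries little work. It is enough to treat one route, with $\delta/R$ in place of $\delta$, and we drop the subscript $r$.

Choose $h>0$ with $\rho+\nu h<\hat\rho$. We say that document $k$ has \emph{class} $j$ if $\lceil S(k)/h\rceil=j$, and let $f_j$ be the probability of class $j$. Then $\sum_jjh\nu f_j\le\rho+\nu h$, so we can choose numbers $c_j>\nu f_j$ with $\sum_jjhc_j\le\hat\rho$. Set
\[
K(y)=\sum_{j\ge1}c_j1\{y<jh\}.
\]
This function is bounded and nonincreasing, and its integral is at most $\hat\rho$. Next, set
\[
V_j(k)=\sup_{k'\ge k}\Bigl[\#\{i\in[k,k']:i\text{ has class }j\}-c_j\bigl(T(k')-T(k)\bigr)\Bigr].
\]
By the ergodic theorem, the bracket divided by $k'$ tends to $f_j-c_j/\nu<0$. So $V_j(k)<\infty$ almost surely.

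For an integer $b$, call document $k$ \emph{regular} if its class $j$ satisfies $j\le b$ and $V_j(k)\le b$. All other documents, including the initial ones, are \emph{irregular}. By dominated convergence, we can choose $b$ so that
\begin{equation}\label{irr}
\nu\,\mathbb E[S(1);\text{ document 1 is irregular}]\le\frac{\eps\delta}{4R}.
\end{equation}

Suppose that regular documents of class $j$ are present at time $t$, and let $k$ be the earliest of them. Since $V_j(k)\le b$, there are at most $c_j(t-T(k))+b$ of them. Since $k$ has not left, $\Delta(s,t)<jh$ for all $s\in[T(k),t]$. Their number is thus at most $c_j\int_0^t1\{\Delta(s,t)<jh\}\,ds+b$. Summing over $j\le b$, the number of regular documents at time $t$ is at most
\begin{equation}\label{reg}
\int_0^tK(\Delta(s,t))\,ds+b^2.
\end{equation}

Let $Z^{\rm irr}(t)$ be the number of irregular documents at time $t$. The service $\int_0^T\lambda Z^{\rm irr}\,dt$ that they receive is at most the sum of the service times of those that have arrived by time $T$. The variables $S(k)1\{k\text{ is irregular}\}$ form a stationary ergodic sequence, so \eqref{irr} gives
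\[
\limsup_{T\to\infty}\av{\lambda Z^{\rm irr}}{[0,T]}\le\frac{\eps\delta}{4R}\qquad\text{almost surely}.
\]
By Markov's inequality, the times at which $Z^{\rm irr}>\eps a/4$ have upper density at most $\delta/R$. Together with \eqref{reg}, this gives \eqref{fluid} for any $B\ge b^2$.\qed

\section{Upper bounds on $\bar p$: Basic inequalities}\label{s6}

The rest of the paper is deterministic, and proves Proposition \ref{main}. No constant chosen below depends on the path, the interval or the levels. In this section, $\cS\subseteq\cR$ and $\gamma\in(0,\eps)$ are arbitrary.

Fubini's theorem and the substitution $y=\Delta_r(s,t)$, now with $s$ fixed, give
\begin{equation}\label{work}
\int_I\lambda_r(t)Y_r^I(t,\ell)\,dt\le\hat\rho\int_I\bigl(1-\ell\lambda_r(s)\bigr)^+ds.
\end{equation}
When $\ell=\ell_r(u)$, the integrand on the right vanishes unless $p_r(s)>u$, by \eqref{P1}. In particular,
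\begin{equation}\label{work2}
\av{\lambda_rY_r^I(\cdot,\ell_r(u))}{I}\le\mu_I(u).
\end{equation}

\begin{lem}\label{energy}
For all levels $u\ge\theta$,
\begin{equation}\label{en}
\av{\bar p\wedge u}{I}\le C_1\bigl(\theta+u\,\mu_I(u)+u\,d(I,\theta;\cS,\gamma)\bigr).
\end{equation}
\end{lem}

\begin{proof}
Write $\cE=\cE(I,\theta;\cS,\gamma)$. We first show that, for each $r$ and each $v\ge\theta$,
\begin{equation}\label{layer}
\int_{I\setminus\cE}1\{p_r>v\}(\Lambda_r-1+2\eps)\,dt\le|\cE|.
\end{equation}
Put $\ell=\ell_r(v)$, and let $t\in I\setminus\cE$ satisfy $p_r(t)>v$. By \eqref{P2}, $\lambda_r(\ell\vee a_r)\le1+\eps$. If $r\notin\cS$, then \eqref{E1} at level $v$ and \eqref{const} give $\Lambda_r\le1-2\eps$, and \eqref{layer} follows. If $r\in\cS$, we multiply \eqref{E2} at level $v$ by $\lambda_r$, and use
\[
\ell\lambda_r\le1+\eps-(1-\ell\lambda_r)^+\qquad\text{and}\qquad(\hat\rho+\gamma)(1+\eps)\le1-2\eps.
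\]
This gives
\[
\Lambda_r-1+2\eps\le\lambda_rY_r^I(t,\ell)-\hat\rho(1-\ell\lambda_r)^+.
\]
By \eqref{work} and the remark after it, the integral of the right side over $\{p_r>v\}\setminus\cE$ is at most $\hat\rho\int_\cE(1-\ell\lambda_r)^+dt\le|\cE|$. So \eqref{layer} holds.

Now integrate \eqref{layer} over $v\in[\theta,u]$ and sum over $r$, to obtain
\[
\int_{I\setminus\cE}Q\,dt\le Ru|\cE|,\qquad\text{where }Q=\sum_r\bigl((p_r\wedge u)-\theta\bigr)^+(\Lambda_r-1+2\eps).
\]
Always $Q\ge-Ru$. When $\bar p\le u$, the first factor in the sum equals $p_r-(p_r\wedge\theta)$, and so $Q\ge\eps\bar p-R\bar\Lambda\theta$ by \eqref{P3}. Hence
\[
\eps\int_{I\setminus\cE}\bar p\,1\{\bar p\le u\}\,dt\le R\bar\Lambda\theta|I|+Ru\mu_I(u)|I|+Ru|\cE|.
\]
The remaining times contribute at most $u\mu_I(u)|I|+u|\cE|$ to $\int_I(\bar p\wedge u)\,dt$. This proves \eqref{en}.
\end{proof}

Because $C_1>1$, the term $u\mu_I(u)$ in \eqref{en} cannot be absorbed by the left side. The inequality does, however, turn any bound on the truncated mean price into a bound with the fixed constant $C_0$, at the cost of lowering the truncation. Set $G(N)=Ne^N$.

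\begin{lem}\label{improve}
Let $N\ge1$.

\textup{(a)} If $d(I,\theta;\cS,\gamma)\le1/G(N)$ and $\av{\bar p\wedge G(N)\theta}{I}\le N\theta$, then $I$ is $(\theta,N)$-tame.

\textup{(b)} If $d(I,\theta;\cS,\gamma)\le1/G(C_0N)$ and $I$ is $(\theta',G(C_0N))$-tame for some $\theta'\in[\theta,N\theta]$, then $I$ is $(\theta,N)$-tame.
\end{lem}

\begin{proof}
In (a), the integral of $\mu_I(u)$ over $[N\theta,G(N)\theta]$ is at most $N\theta$, which is the integral of $\theta/u$ over this interval. So $u\mu_I(u)\le\theta$ for some $u$ in the interval. For this $u$, \eqref{en} gives $\av{\bar p\wedge N\theta}{I}\le\av{\bar p\wedge u}{I}\le3C_1\theta=C_0\theta$.

In (b), we have $\av{\bar p\wedge G(C_0N)\theta}{I}\le C_0\theta'\le C_0N\theta$. Apply (a) with $C_0N$ in place of $N$.
\end{proof}

We prove Proposition \ref{main} by induction on $|\cS|$. The first step is quick.

\begin{lem}\label{base}
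Proposition \ref{main} holds for $\cS=\varnothing$.
\end{lem}

\begin{proof}
Let $t\in I\setminus\cE(I,\theta;\varnothing,\gamma)$. By \eqref{E1}, \eqref{P2} and \eqref{const}, every route with $p_r>\theta$ has $\Lambda_r\le1-2\eps$. So \eqref{P3} gives $\eps\bar p\le R\bar\Lambda\theta$, and $\bar p\le C_1\theta$. With $\delta=1/N$, it follows that $\av{\bar p\wedge N\theta}{I}\le(C_1+1)\theta\le C_0\theta$.
\end{proof}

\section{Upper bounds on $\bar p$ over short intervals}\label{s7}

In this section and the next, we fix a nonempty set $\cS$. The \emph{induction hypothesis} is that Proposition \ref{main} holds for each of the sets $\cS\setminus\{r\}$, $r\in\cS$, for all $\gamma$ and $N$. We write
\[
\ell_\cS(\theta)=\max_{r\in\cS}\ell_r(\theta).
\]
The following lemma passes from one level to a lower one. The ratio of the two levels may be arbitrarily large, provided that $\ell_\cS$ does not decrease by much.

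\begin{lem}\label{descent}
For each $\gamma\in(0,\eps)$ and $N\ge1$, there is an $N'\ge N$ with the following property. Suppose that $\theta'\ge\theta$ are levels with
\[
\beta\ell_\cS(\theta')\le\ell_\cS(N\theta),\qquad d(I,\theta;\cS,\gamma)\le1/N',
\]
and that $I$ is $(\theta',N')$-tame. Then $I$ is $(\theta,N)$-tame.
\end{lem}

\begin{proof}
Set $N_1=G(C_0N)$. Let $\delta$ be given by the induction hypothesis for $\gamma$, $N_1$ and all the sets $\cS\setminus\{r\}$. Set
\[
N_2=N\vee\frac{2C_0}{\eps\delta},\qquad N'=G(C_0N_2).
\]
Note that $N'\ge N_1$ and $1/N'\le\delta/2$. If $\theta'\le N_2\theta$, then $I$ is $(\theta,N_2)$-tame by Lemma \ref{improve}(b), and we are done.

Suppose that $\theta'>N_2\theta$. Lemma \ref{improve}(b), applied at the level $\theta'/N_2$, shows that $I$ is $(\theta'/N_2,N_2)$-tame. So $\mu_I(\theta')\le\eps\delta/2$, by \eqref{markov}. Choose $r\in\cS$ with $\ell_r(N\theta)=\ell_\cS(N\theta)$; then $\beta\ell_r(\theta')\le\ell_r(N\theta)$. By \eqref{work2} and Markov's inequality,
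\[
Y_r^I(t,\ell_r(\theta'))\le\eps a_r(t)
\]
outside a subset of $I$ of measure at most $\delta|I|/2$. If $t$ lies neither in this subset nor in $\cE(I,\theta;\cS,\gamma)$, then \eqref{E2} at level $\theta'$ and \eqref{const} give
\[
Z_r(t)\le\beta\sigma\bigl(\ell_r(\theta')\vee a_r(t)\bigr)\le\sigma\bigl(\ell_r(N\theta)\vee a_r(t)\bigr).
\]
This is \eqref{E1} for route $r$ at level $N\theta$. Hence $d(I,N\theta;\cS\setminus\{r\},\gamma)\le\delta$, and $I$ is $(N\theta,N_1)$-tame by the induction hypothesis. By Lemma \ref{improve}(b), it is $(\theta,N)$-tame.
\end{proof}

The lemma remains true when $N'$ is increased. We will apply it along the following sequence of levels. Given a level $\theta_0$, set $n_j=\beta^{-j}\ell_\cS(\theta_0)$ for $j\ge0$. For $j\ge1$, let $\theta_j$ be the largest of the numbers $\theta_0,2\theta_0,4\theta_0,\ldots$ at which $\ell_\cS\le n_j$. It exists because $\ell_\cS$ is unbounded. For all $j\ge0$,
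\begin{equation}\label{ladder}
\theta_j\le\theta_{j+1},\qquad\ell_\cS(\theta_j)\le n_j\le\ell_\cS(2\theta_j),\qquad\beta\ell_\cS(\theta_{j+1})\le\ell_\cS(2\theta_j).
\end{equation}
We call $(\theta_j,n_j)_{j\ge0}$ the \emph{ladder} from $\theta_0$.

\begin{prop}\label{short}
For each $\gamma\in(0,\eps)$, $N\ge1$ and $L>0$, there is a $\delta>0$ such that $I$ is $(\theta,N)$-tame whenever
\[
|I|\le L\ell_\cS(2\theta)\qquad\text{and}\qquad d(I,\theta;\cS,\gamma)\le\delta.
\]
\end{prop}

\begin{proof}
Choose $j\ge0$ with $\eps\beta^{-j}\ge L\max_rK_r(0)$. Set $N^{(0)}=N\vee2$, and let $N^{(i+1)}$ be the constant $N'$ that Lemma \ref{descent} assigns to $\gamma$ and $N^{(i)}$. Choose $\delta\le1/N^{(j+2)}$ small enough for the induction hypothesis to apply with $\gamma$ and $N^{(j+2)}$ to all the sets $\cS\setminus\{r\}$.

Take the ladder from $\theta_0=2\theta$. By \eqref{ladder}, $\ell_r(2\theta_j)\ge n_j$ for some $r\in\cS$. For this $r$ and all $t\in I$,
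\[
Y_r^I(t,\ell_r(2\theta_j))\le K_r(0)|I|\le K_r(0)Ln_0\le\eps n_j\le\eps\ell_r(2\theta_j).
\]
So, for this route at level $2\theta_j$, \eqref{E2} implies \eqref{E1}. Hence $d(I,2\theta_j;\cS\setminus\{r\},\gamma)\le\delta$, and $I$ is $(2\theta_j,N^{(j+2)})$-tame.

Now apply Lemma \ref{descent} $j+2$ times, along the levels
\[
2\theta_j,\ \theta_j,\ \theta_{j-1},\ \ldots,\ \theta_0,\ \theta.
\]
This is allowed because, by \eqref{ladder}, consecutive levels $u'\ge u$ in the list satisfy $\beta\ell_\cS(u')\le\ell_\cS(2u)$, and each $N^{(i)}\ge2$. We conclude that $I$ is $(\theta,N^{(0)})$-tame.
\end{proof}

\section{Conclusion: Upper bounds on $\bar p$ over arbitrary intervals}\label{s8}

We now remove the restriction on $|I|$ from Proposition \ref{short}, which completes the induction. Fix $\gamma\in(0,\eps)$, and set $\kappa=(\eps-\gamma)/2$ and $\gamma'=\gamma+\kappa<\eps$. Let $I=[t_0,t_1]$ be an interval, let $\theta$ be a level, and write $\cE=\cE(I,\theta;\cS,\gamma)$.

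\subsection*{Restarting at calm times}

We call $s\in I$ \emph{$u$-calm} if
\[
Y_r^I(s,\ell_r(u))\le\kappa\ell_r(u)\qquad\text{for all }r\in\cS.
\]
The left endpoint $t_0$ is calm at every level. For $M>0$, set
\[
\psi_M(t)=\sum_{r\in\cS}\lambda_r(t)\int_{t_0}^tK_r(\Delta_r(v,t))\,1\{\Delta_r(v,t)>M\}\,dv.
\]
This is the rate of service given to fluid that has already received more than $M$ units. As in \eqref{work},
\begin{equation}\label{tail}
\av{\psi_M}{I}\le\tau(M):=\sum_r\int_M^\infty K_r(y)\,dy,
\end{equation}
and $\tau(M)\to0$ as $M\to\infty$.

The next lemma gives two ways of discarding the past at a calm time. At the level $u$, there is no cost. At the lower level $\theta$, there is a cost, which is small on long subintervals.

\begin{lem}\label{restart}
Let $J=[s,t]\subseteq I$, where $s$ is $u$-calm and $u\ge\theta$. Set
\[
D=\frac1\kappa\Bigl(\frac{RM\ell_\cS(u)}{|J|}+\av{\psi_M}{J}\Bigr).
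\]

\textup{(a)} $d(J,u;\cS,\gamma')\le\av{1_\cE}{J}$.

\textup{(b)} $d(J,\theta;\cS,\gamma')\le\av{1_\cE}{J}+D$.

\textup{(c)} For every level $u'$, the fraction of $J$ that is not $u'$-calm is at most $(1+R/\kappa)\mu_J(u')+D$.
\end{lem}

\begin{proof}
For $r\in\cS$ and $t'\in J$, set $O_r(t')=\int_{t_0}^sK_r(\Delta_r(v,t'))\,dv$. Since $K_r$ is nonincreasing,
\begin{equation}\label{old}
Y_r^I(t',\ell)-Y_r^J(t',\ell)=\int_{t_0}^sK_r(\Delta_r(v,t'))\bigl(1-\ell\lambda_r(v)\bigr)^+dv\le Y_r^I(s,\ell)\wedge O_r(t').
\end{equation}
For $\ell=\ell_r(u)$, this is at most $\kappa\ell_r(u)$. So, at level $u$, \eqref{E2} for $I$ and $\gamma$ implies \eqref{E2} for $J$ and $\gamma'$. This proves (a).

By \eqref{Ymon} and calmness,
\[
O_r(t')\le Y_r^I(s,0)\le(\hat\rho+\kappa)\ell_r(u)\le\ell_\cS(u).
\]
The times $t'\in J$ with $\Delta_r(s,t')\le M$ therefore contribute at most $M\ell_\cS(u)$ to $\int_J\lambda_rO_r\,dt'$. At the other times, $\lambda_rO_r$ is at most the $r$th term of $\psi_M$. Hence
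\begin{equation}\label{oldwork}
\sum_{r\in\cS}\av{\lambda_rO_r}{J}\le\kappa D.
\end{equation}
Outside a fraction $D$ of $J$, we thus have $O_r\le\kappa a_r$ for all $r\in\cS$. Together with \eqref{old} for $\ell=\ell_r(\theta)$, this proves (b).

Finally, suppose that $t'\in J$ is not $u'$-calm and that $\bar p(t')\le u'$. By \eqref{P1} and \eqref{old}, some $r\in\cS$ satisfies
\[
\kappa<\lambda_r(t')Y_r^I(t',\ell_r(u'))\le\lambda_r(t')Y_r^J(t',\ell_r(u'))+\lambda_r(t')O_r(t').
\]
By \eqref{work2} for $J$, \eqref{oldwork} and Markov's inequality, such times make up a fraction of $J$ that is at most $R\mu_J(u')/\kappa+D$. Adding the times with $\bar p>u'$ gives (c).
\end{proof}

\subsection*{Choice of constants and typical times}

Let $N\ge1$ be given, and set $\omega=(1-\beta)/2$. We choose constants in the following order.
\begin{enumerate}
\item Choose $N_1\ge1$ with $(1+R/\kappa)C_0/N_1\le\omega/3$, and set $\tilde N=N\vee(C_0+1)N_1$.
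\item Choose $N_2\ge G(\tilde N)\vee(1/\omega)$ at least as large as the constant $N'$ that Lemma \ref{descent} assigns to $\gamma'$ and $2N_1$. Set $\zeta=\kappa/(4N_2)$.
\item Choose $M$ with $\tau(M)\le\zeta/(2N_2)$, and set $L=2RM/\zeta$.
\item Choose $\delta_1\in(0,1/(2N_2)]$ no larger than the constant that Proposition \ref{short} assigns to $\gamma'$, $N_2$ and $L$. Set $\delta=\delta_1/(2N_2)$.
\end{enumerate}
Assume from now on that $|\cE|\le\delta|I|$. We must show that $I$ is $(\theta,N)$-tame.

Call $t\in I$ \emph{typical} if
\begin{equation}\label{typ}
\int_s^t1_\cE\,dv\le\delta_1(t-s)\quad\text{and}\quad\int_s^t\psi_M\,dv\le\zeta(t-s)\qquad\text{for all }s\in[t_0,t].
\end{equation}
The set $\mathcal T$ of typical times is closed and contains $t_0$. The one-sided maximal inequality of F.~Riesz \cite{Ri} states that, for integrable $f\ge0$ and $c>0$, the set of $t\in I$ such that $\av{f}{[s,t]}>c$ for some $s\in[t_0,t)$ has measure at most $c^{-1}\int_If$. With \eqref{tail}, this gives
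\begin{equation}\label{atyp}
|I\setminus\mathcal T|\le\Bigl(\frac\delta{\delta_1}+\frac{\tau(M)}\zeta\Bigr)|I|\le\frac{|I|}{N_2}.
\end{equation}
Let $(\theta_j,n_j)$ be the ladder from $\theta_0=N_1\theta$.

\begin{prop}\label{approach}
Let $t>t_0$ be typical. For each $j\ge0$, there is a $\theta_j$-calm time $s_j\in[t_0,t)$ such that
\begin{equation}\label{where}
s_j\ge t-Ln_j,\qquad\text{and either}\quad s_j=t_0\quad\text{or}\quad s_j\le t-Ln_j/2.
\end{equation}
For any such time, $[s_j,t]$ is $(\theta_j,N_2)$-tame.
\end{prop}

\begin{proof}
We begin with the last assertion. By Lemma \ref{restart}(a) and \eqref{typ}, $d([s_j,t],\theta_j;\cS,\gamma')\le\delta_1$. By \eqref{ladder}, $t-s_j\le Ln_j\le L\ell_\cS(2\theta_j)$. So Proposition \ref{short} applies, and gives tameness.

If $t_0\ge t-Ln_j$, we take $s_j=t_0$. This covers all large $j$, and we continue by downward induction. Suppose that $s_{j+1}$ has been found and that $t_0<t-Ln_j$. Since $n_j=\beta n_{j+1}\ge n_{j+1}/2$, both alternatives in \eqref{where} give $s_{j+1}\le t-Ln_{j+1}/2$. The interval $J=[s_{j+1},t]$ is therefore $(\theta_{j+1},N_2)$-tame, with
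\[
Ln_{j+1}/2\le|J|\le Ln_{j+1}.
\]
We apply Lemma \ref{restart} to $J$, with $u=\theta_{j+1}$. By \eqref{ladder} and \eqref{typ},
\[
D\le\frac1\kappa\Bigl(\frac{2RM}{L}+\zeta\Bigr)=\frac1{2N_2}.
\]
Part (b) of that lemma gives $d(J,\theta;\cS,\gamma')\le1/N_2$. The same bound then holds at the level $\theta_j/N_1\ge\theta$.

By \eqref{ladder}, $\beta\ell_\cS(\theta_{j+1})\le\ell_\cS(2N_1\cdot\theta_j/N_1)$. So Lemma \ref{descent} applies to $J$, with $\gamma'$, $2N_1$ and the levels $\theta_{j+1}\ge\theta_j/N_1$. It shows that $J$ is $(\theta_j/N_1,2N_1)$-tame, and hence $(\theta_j/N_1,N_1)$-tame. By \eqref{markov}, $\mu_J(\theta_j)\le C_0/N_1$. By Lemma \ref{restart}(c), the fraction of $J$ that is not $\theta_j$-calm is at most
\[
\frac\omega3+\frac1{2N_2}<\omega.
\]
The subinterval $[t-Ln_{j+1}/2,\ t-Ln_j/2]$ of $J$ has length $\omega Ln_{j+1}\ge\omega|J|$. It must therefore contain a $\theta_j$-calm time $s_j$. This time satisfies \eqref{where}, because $n_{j+1}/2\le n_j$.
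\end{proof}

\subsection*{Completion of the induction}

\begin{proof}[Proof of Proposition \ref{main}]
The case $\cS=\varnothing$ is Lemma \ref{base}. For nonempty $\cS$, we assume the induction hypothesis and continue with the notation above.

By Proposition \ref{approach} with $j=0$, each typical $t>t_0$ is the right endpoint of a $(\theta_0,N_2)$-tame subinterval of $I$ that either starts at $t_0$ or has length at least $Ln_0/2$. Select such an interval for the largest typical time. Then select one for the largest typical time that does not exceed the left endpoint of the interval just selected, and continue until this typical time is $t_0$. The procedure stops after finitely many steps. It produces $(\theta_0,N_2)$-tame intervals with disjoint interiors that cover $\mathcal T\setminus\{t_0\}$. Summing over these intervals, and using \eqref{atyp} for the rest of $I$, we obtain
\[
\av{\bar p\wedge N_2\theta_0}{I}\le C_0\theta_0+\theta_0=(C_0+1)N_1\theta\le\tilde N\theta.
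\]
Moreover, $N_2\theta_0\ge G(\tilde N)\theta$ and $d(I,\theta;\cS,\gamma)\le\delta\le1/G(\tilde N)$. By Lemma \ref{improve}(a), $I$ is $(\theta,\tilde N)$-tame, and hence $(\theta,N)$-tame.
\end{proof}

This completes the proof of Theorem \ref{t1}.

\begin{thebibliography}{99}

\bibitem{BM} Bonald, T. and Massouli\'e, L. (2001). Impact of fairness on Internet performance. In \emph{Proceedings of ACM Sigmetrics} 82--91.

\bibitem{Br} Bramson, M. (2010). Network stability under max--min fair bandwidth sharing. \emph{Ann. Appl. Probab.} \textbf{20} 1126--1176.

\bibitem{CST} Chiang, M., Shah, D. and Tang, A. (2006). Stochastic stability under network utility maximization: General file size distribution. In \emph{Proceedings of the 44th Allerton Conference on Communication, Control and Computing}.

\bibitem{Da} Davis, M. H. A. (1993). \emph{Markov Models and Optimization}. Chapman \& Hall, London.

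\bibitem{DLK} de Veciana, G., Lee, T. J. and Konstantopoulos, T. (2001). Stability and performance analysis of networks supporting elastic services. \emph{IEEE/ACM Trans. Networking} \textbf{9} 2--14.

\bibitem{FW} Fu, Y. and Williams, R. J. (2020). Stability of a subcritical fluid model for fair bandwidth sharing with general file size distributions. \emph{Stochastic Systems} \textbf{10} 251--273.

\bibitem{GW} Gromoll, H. C. and Williams, R. J. (2009). Fluid limits for networks with bandwidth sharing and general document size distributions. \emph{Ann. Appl. Probab.} \textbf{19} 243--280.

\bibitem{Lee} Lee, N. H. (2008). A sufficient condition for stochastic stability of an Internet congestion control model in terms of fluid model stability. Ph.D. thesis, Univ. California, San Diego.

\bibitem{Mas} Massouli\'e, L. (2007). Structural properties of proportional fairness: Stability and insensitivity. \emph{Ann. Appl. Probab.} \textbf{17} 809--839.

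\bibitem{MR} Massouli\'e, L. and Roberts, J. (2000). Bandwidth sharing and admission control for elastic traffic. \emph{Telecommunication Systems} \textbf{15} 185--201.

\bibitem{MT} Meyn, S. P. and Tweedie, R. L. (1993). Generalized resolvents and Harris recurrence of Markov processes. In \emph{Doeblin and Modern Probability. Contemp. Math.} \textbf{149} 227--250.

\bibitem{MW} Mo, J. and Walrand, J. (2000). Fair end-to-end window-based congestion control. \emph{IEEE/ACM Trans. Networking} \textbf{8} 556--567.

\bibitem{PTFA} Paganini, F., Tang, A., Ferragut, A. and Andrew, L. L. H. (2012). Network stability under alpha fair bandwidth allocation with general file size distribution. \emph{IEEE Trans. Automat. Control} \textbf{57} 579--591.

\bibitem{Ri} Riesz, F. (1932). Sur un th\'eor\`eme de maximum de MM. Hardy et Littlewood. \emph{J. London Math. Soc.} \textbf{7} 10--13.

\bibitem{YOY} Ye, H.-Q., Ou, J. and Yuan, X.-M. (2005). Stability of data networks: Stationary and bursty models. \emph{Oper. Res.} \textbf{53} 107--125.

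\end{thebibliography}
\end{document}
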